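\documentclass[10pt]{article}
\usepackage{times,amsmath,amssymb}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newenvironment{proof}{\noindent{\bf Proof:}}{$\Box$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bk}{{\bf k}}
\newcommand{\bl}{{\bf l}}
\newcommand{\bz}{{\bf 0}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}

\title{Word series and unstable elliptic equilibria\\ of polynomial Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct explicit polynomial Hamiltonians with a nonresonant elliptic equilibrium that is Lyapunov unstable. With three or more degrees of freedom the frequencies may be prescribed at will, subject only to the necessary condition that they are not all of one sign. With two degrees of freedom we give a family for which stability is equivalent to an arithmetic condition that fails for a dense set of irrational frequency ratios. We also give, for each nonresonant frequency vector, a polynomial Hamiltonian whose Birkhoff normal form diverges. The proofs treat each energy level as a perturbed integrable problem and use averaging of first and second order, which corresponds to the words with one and two letters in its extended word series.
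\end{abstract}

\medskip

\noindent{\bf Keywords:} Hamiltonian systems, elliptic equilibria, Lyapunov stability, extended word series, averaging, resonances, small divisors, Birkhoff normal forms.

\section{Introduction}

This paper deals with the Lyapunov stability of the origin for Hamiltonians with $d\geq 2$ degrees of freedom of the form
\begin{equation}\label{eq:elliptic}
H(x)=\omega\cdot I+\calO(\|x\|^3),\qquad x=(q,p)\in\R^{2d},\qquad I_j=\frac{q_j^2+p_j^2}{2},
\end{equation}
where the frequencies $\omega_j$ are real and nonzero. If they all have the same sign, conservation of energy implies stability. If the signs differ but $\omega$ is {\em nonresonant} ($\bk\cdot\omega\neq0$ for $\bz\neq\bk\in\Z^d$), a formal canonical change of variables turns $H$ into a series in the actions $I_j$, its Birkhoff normal form. The origin is then stable to all orders of perturbation theory, and the question of its true stability goes back to Birkhoff \cite{birkhoff}. We show that stability may fail for {\em polynomial} Hamiltonians, for each $d\geq2$. For instance, the system with Hamiltonian
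\[
\big(I_1-\sqrt2\,I_2+\sqrt3\,I_3+I_1I_3\big)\big((1+q_1p_1)^2+q_1^4\big)\big((1+q_2p_2)^2+q_2^4\big)
\]
has solutions that start arbitrarily close to the origin and travel arbitrarily far from it.

For $d=2$, Arnold \cite{arnold61} proved stability under a nondegeneracy condition on the normal form. For any $d$, if $H$ is analytic and $\omega$ is {\em Diophantine} ($|\bk\cdot\omega|\geq c\|\bk\|^{-\tau}$ for some $c,\tau>0$), an escape takes an exponentially long time \cite{gdfgs}. Unstable nonresonant examples of class $C^\infty$ were given by Douady \cite{douady} and, for $d=2$, by Trujillo \cite{trujillo}. The first analytic examples are due to Fayad \cite{fayad}, whose article is the closest to ours. His Hamiltonians are entire functions defined by infinite series. They realize every nonresonant $\omega$ with entries of both signs when $d\geq4$, and certain Liouville vectors when $d=3$. For the related problem of elliptic fixed points of analytic area-preserving maps, see Berger \cite{berger}. These results leave three questions open. Can a Diophantine equilibrium of an analytic Hamiltonian be unstable when $d=3$? Can a nonresonant one be unstable when $d=2$? Is there, for some $d$, a nonresonant polynomial example? We answer all three in the affirmative; we know of no earlier answer to any of them.

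The convergence of the normal form has a parallel history. Siegel \cite{siegel} proved that the normalizing transformation generically diverges. For the normal form itself, P\'erez-Marco \cite{pm} showed that one divergent example implies generic divergence. Gong \cite{gong} found examples with Liouville frequencies, Krikorian \cite{krikorian} established generic divergence in the Diophantine case, and Fayad \cite{fayad} gave explicit entire examples. These constructions rely on the freedom to choose infinitely many Taylor coefficients. We obtain divergence with a polynomial of degree 12.

Our approach uses classical averaging, which we write in the language of the extended word series of Murua and Sanz-Serna \cite{mss} (see also \cite{cms}). There the rotation of the angles in a perturbed integrable problem is kept exact and the Fourier modes of the perturbation serve as letters. Expansions are ordered by the number of letters rather than by polynomial degree, and only the nonoscillatory words remain in the normal form. We apply averaging not to $H$ but to its energy levels, with the energy in the role of the small parameter. The perturbation is then the {\em reciprocal} of a polynomial. It has infinitely many modes, so that resonances of arbitrarily high order act through words with a single letter. From \cite{fayad} we borrow the term $I_1I_3$, which tunes two oscillators into resonance, and the use of a conserved quantity as a small parameter. In \cite{fayad} that quantity is a fourth action.

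The material is arranged in the following way.

Section~\ref{s:pert} turns energy levels into perturbed integrable problems and introduces the perturbation, a product of two Poisson kernels. Section~\ref{s:words} computes the contributions of the words with one and two letters. The former produce a drift along each resonance and the latter produce a twist.

Section~\ref{s:unstable} contains the main results. For $d\geq3$, Theorem~\ref{th:three} gives an unstable Hamiltonian of degree 12 for every $\omega$ with entries of both signs. For $d=2$, Theorem~\ref{th:two} gives a family of degree 10 and determines exactly the frequencies for which it is stable.

Divergent normal forms are the subject of Section~\ref{s:div}. The longer proofs are gathered in Section~\ref{s:technical}.

\section{Perturbed integrable problems}
\label{s:pert}

\subsection{Notation}

We write $\|\cdot\|$ for the Euclidean norm, $\T=\R/2\pi\Z$, and $|\bk|=|k_1|+|k_2|$ for $\bk\in\Z^2$. The angles $\theta_j$ are defined by
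\[
z_j=p_j+iq_j=\sqrt{2I_j}\,\exp(i\theta_j).
\]
The Poisson bracket is
\[
\{F,H\}=\partial_qF\cdot\partial_pH-\partial_pF\cdot\partial_qH
=\partial_\theta F\cdot\partial_IH-\partial_IF\cdot\partial_\theta H,
\]
so that $(d/dt)F=\{F,H\}$ along the solutions of the system with Hamiltonian $H$. For brevity we call these the solutions of $H$.

\subsection{The energy as a small parameter}

The following is Poincar\'e's classical change of time, see e.g.\ \cite[Section VIII.2]{hlw}.

\begin{lemma}\label{le:time}
Let $H_0$ and $G>0$ be smooth functions, let $\epsilon\in\R$, and set
\[
H=H_0/G,\qquad K_\epsilon=H_0+\epsilon G.
\]
The sets $\{H=-\epsilon\}$ and $\{K_\epsilon=0\}$ coincide. Each solution $x(s)$ of $K_\epsilon$ in this set becomes a solution of $H$ after the change of time $dt=G(x(s))\,ds$.
\end{lemma}

\begin{proof}
We have $K_\epsilon=G\,(H+\epsilon)$, and hence $\nabla K_\epsilon=G\,\nabla H$ wherever $H=-\epsilon$.
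\end{proof}

If $H_0$ depends only on the actions, the dynamics of $H$ at small energy is therefore that of a perturbed integrable problem, with perturbation $G$.

\subsection{The perturbation}

We need $1/G$ to be a polynomial, and we need the mean of $G$ over the angles to be constant, so that it does not move the frequencies away from a resonance. Both demands are met with the help of
\[
P_j=(1+q_jp_j)^2+q_j^4,\qquad u_j=\frac{z_j^2}{2(I_j-i)}=\frac{I_j\exp(2i\theta_j)}{I_j-i},\qquad j=1,2.
\]
The functions $u_j$ are smooth and $|u_j|^2=I_j^2/(1+I_j^2)<1$. Put $u^{(m)}=u^m$ for $m\geq0$ and $u^{(m)}=\bar u^{-m}$ for $m<0$. The Poisson kernel of the unit disc is
\[
\Pi(u)=\frac{1-|u|^2}{|1-u|^2}={\rm Re}\,\frac{1+u}{1-u}=\sum_{m\in\Z}u^{(m)}.
\]

\begin{lemma}\label{le:poisson}
The polynomial $P_j$ is positive and $1/P_j=\Pi(u_j)$.
\end{lemma}

\begin{proof}
We have $P_j=|1+q_jz_j|^2$ and $1+q_jz_j=1+iI_j-iz_j^2/2=(1+iI_j)(1-u_j)$. Furthermore $1+I_j^2=1/(1-|u_j|^2)$.
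\end{proof}

In the rest of the paper, $G$ is the function in $\R^4$ given by
\begin{equation}\label{eq:G}
G=\frac{1}{P_1P_2}=\sum_{\bk\in\Z^2}G_\bk,\qquad G_\bk=u_1^{(k_1)}u_2^{(k_2)}.
\end{equation}
The series and its derivatives converge uniformly on bounded sets. Since $G_\bk=\calO(\|x\|^{2|\bk|})$, (\ref{eq:G}) is also an identity between formal power series. Note that $G_\bz=1$, that
\begin{equation}\label{eq:mode}
G_\bk(I,\theta+v)=\exp(2i\bk\cdot v)\,G_\bk(I,\theta),
\end{equation}
and that
\begin{equation}\label{eq:gk}
g_\bk(I):=G_\bk G_{-\bk}=\Big(\frac{I_1^2}{1+I_1^2}\Big)^{|k_1|}\Big(\frac{I_2^2}{1+I_2^2}\Big)^{|k_2|}.
\end{equation}

\section{Word series and averaging}
\label{s:words}

In this section $x\in\R^4$.

\subsection{Extended word series}

Let $\nu\in\R^2$ and let $\Phi_t$ be the flow of $\nu\cdot I$, i.e.\ the rotation $\theta\mapsto\theta+t\nu$. Denote by $f_\bk$ the Hamiltonian vector field of $G_\bk$. If $x(t)$ is a solution of $\nu\cdot I+\epsilon G$, then $y(t)=\Phi_{-t}(x(t))$ satisfies
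\[
\frac{d}{dt}y=\epsilon\sum_{\bk\in\Z^2}\exp(2i\bk\cdot\nu t)\,f_\bk(y).
\]
Picard iteration gives the extended word series of \cite{mss}, which in our notation reads
\[
x(t)=\Phi_t\Big(x(0)+\sum_{n\geq1}\epsilon^n\sum_{\bk_1,\dots,\bk_n}\alpha_{\bk_1\cdots\bk_n}(t)\,f_{\bk_1\cdots\bk_n}(x(0))\Big).
\]
Here $f_{\bk_1\cdots\bk_n}=(\partial_xf_{\bk_2\cdots\bk_n})f_{\bk_1}$, and the coefficients are iterated integrals that do not depend on $G$. The first of them is $\alpha_\bk(t)=\int_0^t\exp(2i\bk\cdot\nu s)\,ds$. The word $\bk_1\cdots\bk_n$ is {\em oscillatory} if $(\bk_1+\cdots+\bk_n)\cdot\nu\neq0$, and such words may be formally removed by a canonical change of variables \cite[Theorem 1]{mss}.

We only need words with one or two letters, for which the construction agrees with classical averaging of first and second order \cite{akn}. All the statements that we use are proved below.

\subsection{Words with one letter}

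We call $\bl\in\Z^2$ {\em admissible} if $l_1$ and $l_2$ are positive and coprime. Suppose that $\nu\neq0$, $\bl\cdot\nu=0$ and $T\nu\in2\pi\Z^2$. The nonoscillatory letters are the multiples of $\bl$. For them $\alpha_\bk(T)=T$, and for the other letters $\alpha_\bk(T)=0$. Therefore
\begin{equation}\label{eq:average}
\int_0^TG\circ\Phi_t\,dt=\sum_\bk\alpha_\bk(T)\,G_\bk=T\,\overline G_\bl,
\end{equation}
where
\[
\overline G_\bl=\sum_{m\in\Z}G_{m\bl}=\Pi(\zeta),\qquad \zeta=u_1^{l_1}u_2^{l_2}.
\]

The next lemma, proved in Section~\ref{ss:trunc}, bounds the effect of the longer words and of a small detuning $\eta$. What matters is that the constant does not depend on $\bl$ or $\nu$. We denote by $\|F\|_R$ the $C^2$ norm of $F$ in the ball $\|x\|\leq R+1$.

\begin{lemma}\label{le:trunc}
For each $R\geq1$ there is $C_1\geq1$ with the following property. Assume that $\bl$ is admissible, $\nu\neq0$, $\bl\cdot\nu=0$, $T\geq1$, $T\nu\in2\pi\Z^2$, and
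\[
0<\epsilon\leq\frac{1}{C_1T},\qquad\|\eta\|\leq\epsilon^2.
\]
Then each solution of $(\nu+\eta)\cdot I+\epsilon G$ with $\|x(0)\|\leq R$ exists in $[0,T]$ and, for each smooth function $F$,
\[
\big|F(x(T))-F(x(0))-\epsilon T\,\{F,\overline G_\bl\}(x(0))\big|\leq C_1\|F\|_R\,\epsilon^2T^2.
\]
\end{lemma}

The averaged Hamiltonian $\overline G_\bl$ is a harmonic function of $\zeta$. Its harmonic conjugate
\[
V_\bl={\rm Im}\,\frac{1+\zeta}{1-\zeta}=\frac{2\,{\rm Im}\,\zeta}{|1-\zeta|^2}
\]
grows along the averaged flow, and will be used in the manner of a Chetaev function.

\begin{lemma}\label{le:chetaev}
For each $R\geq1$ there are $c_0,M>0$ such that, for all admissible $\bl$, we have $\|V_\bl\|_R\leq M$ and
\[
\{V_\bl,\overline G_\bl\}\geq c_0V_\bl^2\qquad\mbox{for }\|x\|\leq R.
\]
\end{lemma}

\begin{proof}
In the ball $\|x\|\leq R+1$ we have $|u_j|\leq\rho$ for some $\rho<1$. As $\zeta$ is a product of $n=|\bl|\geq2$ factors $u_j$, its derivatives of order $\leq2$ are $\calO(n^2\rho^{n-2})$, and so are bounded independently of $\bl$. Since also $|\zeta|\leq\rho$, the first claim follows.

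For the second we may assume, by continuity, that $I_1I_2\neq0$. From $\partial_\theta\zeta=2i\zeta\,\bl$ and (\ref{eq:gk}),
\[
\{\zeta,\bar\zeta\}=2i\,\bl\cdot\partial_I|\zeta|^2=2i\,|\zeta|^2\sum_{j=1}^2\frac{2l_j^2}{I_j(1+I_j^2)}.
\]
For the function $f=(1+\zeta)/(1-\zeta)=\overline G_\bl+iV_\bl$ we have both $\{f,\bar f\}=2i\{V_\bl,\overline G_\bl\}$ and $\{f,\bar f\}=4|1-\zeta|^{-4}\{\zeta,\bar\zeta\}$. Hence
\[
\{V_\bl,\overline G_\bl\}=\frac{4|\zeta|^2}{|1-\zeta|^4}\sum_{j=1}^2\frac{2l_j^2}{I_j(1+I_j^2)}\geq\frac{V_\bl^2}{R^2(1+R^4)},
\]
as required.
\end{proof}

\subsection{Words with two letters}

Now let $H_0=\omega\cdot I+\calO(\|I\|^2)$ be a polynomial in $I_1,I_2$, with $\omega\in\R^2$ nonresonant, and put $\Omega=\partial_IH_0$. The only nonoscillatory letter is $\bz$, which contributes a constant. The first nontrivial term in the normal form comes from the words with two letters $\bk$, $-\bk$.

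If $Q=\sum_\bk Q_\bk$ is a formal power series in $x$ whose components transform as in (\ref{eq:mode}), we set
\[
\calS Q=\sum_{\bk\neq\bz}\frac{Q_\bk}{2i\,\bk\cdot\Omega}.
\]
This is again a formal power series, real if $Q$ is real, and $\{H_0,\calS Q\}=Q_\bz-Q$. We write $L_\chi F=\{F,\chi\}$.

\begin{lemma}\label{le:two}
Let $\chi_1=\calS G$ and $\chi_2=\frac12\calS\{G,\chi_1\}$. Then, as formal series in $x$ and $\epsilon$,
\[
\exp(\epsilon^2L_{\chi_2})\exp(\epsilon L_{\chi_1})\,(H_0+\epsilon G)=H_0+\epsilon+\epsilon^2N(I)+\calO(\epsilon^3),
\]
where
\begin{equation}\label{eq:N}
N=-\frac12\sum_{\bk\neq\bz}\bk\cdot\partial_I\Big(\frac{g_\bk}{\bk\cdot\Omega}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Since $\{H_0,\chi_1\}=1-G$, applying $\exp(\epsilon L_{\chi_1})$ yields $H_0+\epsilon+\epsilon^2Q+\calO(\epsilon^3)$ with $Q=\frac12\{G,\chi_1\}$. The other exponential replaces $Q$ by $Q_\bz$. If $\psi_\bk=G_\bk/(2i\bk\cdot\Omega)$, then (\ref{eq:mode}) gives $\{G_{-\bk},\psi_\bk\}=-2i\,\bk\cdot\partial_I(G_{-\bk}\psi_\bk)$. Summation over $\bk\neq\bz$ shows that $Q_\bz=N$.
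\end{proof}

\section{Unstable equilibria}
\label{s:unstable}

Our examples have a property that is stronger than Lyapunov instability.

\begin{definition}
The origin is {\em strongly unstable} if, whenever $0<r<R$, there is a solution with $\|x(0)\|\leq r$ and $\|x(t)\|\geq R$ for some $t>0$.
\end{definition}

\subsection{Escape along a resonance}

The instability statements all follow from one result in $\R^4$. Its proof, given in Section~\ref{ss:escape}, combines Lemmas~\ref{le:time}, \ref{le:trunc} and \ref{le:chetaev}.

\begin{proposition}\label{pr:escape}
Given $b\geq1$ and $R\geq1$, there is $\delta_0>0$ with the following property. Let $\Omega\in\R^2$ satisfy $\Omega_1\Omega_2<0$ and $1/b\leq|\Omega_j|\leq b$. Let $0<\delta<\delta_0$ and $|h|\leq\delta$, and assume that
\begin{equation}\label{eq:near}
|\bl\cdot\Omega|\leq\delta^{10|\bl|}
\end{equation}
for some admissible $\bl$. Then the Hamiltonian $(\Omega\cdot I+h)P_1P_2$ has a solution with $\|x(0)\|^2\leq12b\delta$ and $\|x(t)\|=R$ for some $t$ with $0<t\leq\delta^{-10|\bl|}$.
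\end{proposition}

\subsection{Three or more degrees of freedom}

\begin{theorem}\label{th:three}
Let $d\geq3$ and let $\omega\in\R^d$ satisfy $\omega_1\omega_2<0$. The origin is strongly unstable for the polynomial Hamiltonian of degree 12
\begin{equation}\label{eq:H3}
H=(\omega\cdot I+I_1I_3)\,P_1P_2.
\end{equation}
More precisely, there are $C>0$ and a sequence of positive numbers $r_m\rightarrow0$ such that, for each $R\geq1$ and all sufficiently large $m$, some solution has $\|x(0)\|\leq r_m$ and $\|x(t)\|\geq R$ at a time
\begin{equation}\label{eq:timebound}
0<t\leq\exp\big(Cr_m^{-1}\log r_m^{-1}\big).
\end{equation}
\end{theorem}

\begin{proof}
The actions $I_3,\dots,I_d$ are conserved. If $I_3=a$ and $I_j=0$ for $j>3$, the first two degrees of freedom are governed by the Hamiltonian of Proposition~\ref{pr:escape}, with
\[
\Omega=(\omega_1+a,\omega_2),\qquad h=\omega_3a.
\]
Fix $b$ so that $1/b\leq|\Omega_j|\leq b$ for all small $a\geq0$, and put $\mu=-\omega_1/\omega_2>0$.

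If $\mu$ is rational, take $a=0$ and the admissible $\bl$ with $l_2/l_1=\mu$. Then $\bl\cdot\Omega=0$ and $h=0$. For every small $r$ the proposition applies with $\delta=r^2/(12b)$, and the escape time is at most polynomial in $1/r$.

If $\mu$ is irrational, the convergents $l_2/l_1$ of its continued fraction satisfy $|\mu-l_2/l_1|<1/l_1^2$ and lie alternately on either side of $\mu$. Hence there are infinitely many admissible $\bl$ with
\[
0<a:=\omega_2(\mu-l_2/l_1)<|\omega_2|/l_1^2.
\]
For this value of $a$ we have $\bl\cdot\Omega=0$. Since $n=|\bl|\leq(2+\mu)l_1$, there is $A\geq1$, depending only on $\omega$, such that $a$ and $|h|$ do not exceed $\delta=A/n^2$. For large $n$ the proposition gives a solution in $\R^{2d}$ with
\[
\|x(0)\|^2\leq12b\delta+2a\leq14bA/n^2=:r^2
\]
that reaches $\|x\|\geq R$ in a time at most $\delta^{-10n}\leq n^{20n}$. As $n$ is a constant multiple of $1/r$, this is a bound of the form (\ref{eq:timebound}).
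\end{proof}

The quadratic part of (\ref{eq:H3}) is $\omega\cdot I$. After relabelling the degrees of freedom if necessary, we obtain a complete description of the frequencies that allow instability.

\begin{corollary}
Let $d\geq3$ and let $\omega\in\R^d$ have nonzero entries. There is an analytic Hamiltonian (\ref{eq:elliptic}) for which the origin is unstable if and only if $\omega$ has entries of both signs. In that case there is a polynomial one of degree 12.
\end{corollary}

\begin{remark}Nondegeneracy. \em
Let $d=3$ and let $\omega$ be nonresonant. The Hamiltonian (\ref{eq:H3}) has no cubic terms and its quartic part is $I_1I_3+2(\omega\cdot I)(q_1p_1+q_2p_2)$. Its normal form is therefore $\omega\cdot I+I_1I_3+\calO(\|I\|^3)$. The quadratic form $I_1I_3$ is nondegenerate on the plane $\omega\cdot I=0$. This is the isoenergetic nondegeneracy condition, which for $d=2$ implies stability \cite{arnold61}.
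\end{remark}

\begin{remark}Escape times. \em
For Diophantine $\omega$, a solution that starts at distance $r$ from the origin needs a time at least $\exp(cr^{-\sigma})$ to escape, for some $c,\sigma>0$ \cite{gdfgs}. Thus (\ref{eq:timebound}) has the right form, although we do not claim that the power of $r_m$ is optimal.
\end{remark}

\subsection{Two degrees of freedom}

When $d=2$ no third action is available to tune the frequencies, and (\ref{eq:near}) has to be supplied by $\omega$ itself. We define
\[
\lambda(\omega)=\inf_{\bz\neq\bk\in\Z^2}|\bk\cdot\omega|^{1/|\bk|}.
\]
The equality $\lambda(\omega)=0$ is of the type introduced by Cremer \cite{cremer} in the linearization problem for holomorphic maps.

\begin{theorem}\label{th:two}
Let $\omega\in\R^2$ satisfy $\omega_1\omega_2<0$ and consider the polynomial Hamiltonian of degree 10
\begin{equation}\label{eq:H2}
H=(\omega_1I_1+\omega_2I_2)\,P_1P_2.
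\end{equation}
\begin{enumerate}
\item If $\lambda(\omega)=0$, the origin is strongly unstable.
\item If $\lambda(\omega)>0$, the origin is Lyapunov stable.
\end{enumerate}
\end{theorem}

The proof is in Section~\ref{ss:two}. In the first case the words with one letter drive the solutions away. In the second, the twist due to the words with two letters creates invariant tori that confine them.

\begin{example}\em
Let $a_1=2$, $a_{j+1}=a_j^{a_j}$, $\mu=\sum_j1/a_j$ and $\omega=(\mu,-1)$. The $j$-th partial sum has the form $m_j/a_j$ with $m_j<a_j$. For $\bk=(a_j,m_j)$ we have $0<\bk\cdot\omega\leq2a_j^{1-a_j}$ and $|\bk|\leq2a_j$. Hence $\mu$ is irrational and $\lambda(\omega)=0$: the origin is nonresonant and strongly unstable. $\Box$
\end{example}

\begin{remark}\em
For $\omega=(\mu,-1)$, the values $\mu>0$ that give stability include the Diophantine numbers and so have full measure. The values that give instability form a dense $G_\delta$ set, because, for each $j$, the set where $|\bk\cdot\omega|<j^{-|\bk|}$ for some $\bk\neq\bz$ is open and contains the rationals. In particular, the stability of elliptic equilibria of polynomial Hamiltonians is not a semialgebraic property of the coefficients. For general vector fields the corresponding fact is due to Arnold \cite{arnold70}.
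\end{remark}

\begin{remark}\em
Our examples are not generic. In the space of actions their zero energy level is a union of straight half-lines, which violates the steepness condition of Nekhoroshev \cite{nekh}; drift along such lines is a well-known feature of nonsteep systems. We make no claim about generic instability, nor about general Diophantine equilibria with $d=2$.
\end{remark}

\section{Divergent normal forms}
\label{s:div}

If the frequencies $\Omega$ vary along the curve $H_0=0$, the terms of (\ref{eq:N}) have poles on that curve which accumulate at the origin. For the Hamiltonian below these poles are double, have no residue and have positive leading coefficients, so that they cannot cancel. The details are in Section~\ref{ss:div}. Divergence is also detected at second order in the perturbation in \cite{fayad}.

\begin{theorem}\label{th:div}
Let $d\geq2$ and let $\omega\in\R^d$ be nonresonant, with entries of any signs. The Birkhoff normal form of the polynomial of degree 12
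\[
H=\Big(\omega_1I_1+\omega_2I_2+\frac12I_1^2\Big)P_1P_2+\sum_{j=3}^d\omega_jI_j
\]
is divergent.
\end{theorem}

P\'erez-Marco \cite{pm} proved that, in a finite-dimensional real affine space of analytic Hamiltonians with a common nonresonant quadratic part, the normal form converges either for all members or only for a set of Lebesgue measure zero. Theorem~\ref{th:div} excludes the first alternative for spaces of polynomials.

\begin{corollary}
Let $d\geq2$, let $\omega\in\R^d$ be nonresonant and let $D\geq12$. Almost every polynomial Hamiltonian (\ref{eq:elliptic}) of degree at most $D$ has a divergent Birkhoff normal form.
\end{corollary}

\section{Technical results}
\label{s:technical}

We now give the proofs that were postponed.

\subsection{Proof of Lemma~\ref{le:trunc}}
\label{ss:trunc}

In this proof $C$ denotes constants that depend only on $R$. The function $y(t)=\Phi_{-t}(x(t))$ is a solution of the time-dependent Hamiltonian $\eta\cdot I+\epsilon\,G\circ\Phi_t$. The maps $\Phi_t$ are orthogonal, so $\|G\circ\Phi_t\|_R\leq C$. Since $\|\eta\|\leq\epsilon^2\leq\epsilon$, we have $\|dy/dt\|\leq C\epsilon$ as long as $\|y\|\leq R+1$. If $C_1$ is large enough, $y$ therefore exists and stays in that ball for $0\leq t\leq T$, and $\|y(t)-y(0)\|\leq C\epsilon T$.

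As $\Phi_T$ is the identity, $y(T)=x(T)$ and
\[
F(x(T))-F(x(0))=\int_0^T\{F,\eta\cdot I\}(y(t))\,dt+\epsilon\int_0^T\{F,G\circ\Phi_t\}(y(t))\,dt.
\]
The first term is bounded by $C\|F\|_R\epsilon^2T\leq C\|F\|_R\epsilon^2T^2$. Replacing $y(t)$ by $y(0)=x(0)$ changes the second term by at most $C\|F\|_R\epsilon^2T^2$. By (\ref{eq:average}), after this replacement it equals $\epsilon T\{F,\overline G_\bl\}(x(0))$.

\subsection{Proof of Proposition~\ref{pr:escape}}
\label{ss:escape}

Write $H=(\Omega\cdot I+h)P_1P_2$ and
\[
n=|\bl|\geq2,\qquad v=\delta^{2n},\qquad\epsilon=\delta^{5n}.
\]
Each smallness requirement on $\delta$ below depends only on $b$ and $R$, and not on $n$.

We first choose the initial condition. Consider the rectangle of actions
\[
\delta\leq|\Omega_j|I_j\leq3\delta,\qquad j=1,2.
\]
For $I$ in this rectangle take $\theta_2=0$ and take $\theta_1$, depending continuously on $I$, so that $\arg\zeta=\pi/2$. This defines a connected set $X\subset\R^4$ on which $\|x\|^2\leq12b\delta$. For small $\delta$ we have on $X$ the inequalities $\|x\|<R$, $P_1P_2\geq1/2$ and $|u_j|\geq\delta^2$. It follows that
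\[
V_\bl=\frac{2|\zeta|}{1+|\zeta|^2}\geq|\zeta|\geq v\qquad\mbox{on }X.
\]
Since $\Omega_1\Omega_2<0$, the function $\Omega\cdot I$ takes on $X$ both values $\pm2\delta$. Thus $H$ takes on $X$ a positive value and a value $\leq-\delta/2$. As $\epsilon\leq\delta/2$, there is $x_0\in X$ with $H(x_0)=-\epsilon$.

Next put $\eta=(\bl\cdot\Omega)\,\bl/\|\bl\|^2$ and $\nu=\Omega-\eta$. Then $\bl\cdot\nu=0$ and, by (\ref{eq:near}), $\|\eta\|\leq\epsilon^2$. We may write $\nu=\kappa(l_2,-l_1)$, where $|\kappa|n=|\nu_1|+|\nu_2|\geq1/b$ for small $\delta$. Let $T$ be the least multiple of $2\pi/|\kappa|$ with $T\geq1$. Then $T\nu\in2\pi\Z^2$ and $T\leq1+2\pi bn$. The quantity $T\delta^n$ tends to $0$ with $\delta$, uniformly in $n$. With the constants of Lemmas~\ref{le:trunc} and \ref{le:chetaev}, we therefore have, for small $\delta$,
\[
C_1\epsilon T\leq1,\qquad C_1M\epsilon T\leq c_0v^2/2.
\]

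Let $x(s)$ be the solution of $K_\epsilon=\Omega\cdot I+h+\epsilon G$ with $x(0)=x_0$, and let $v_m=V_\bl(x(mT))$. If $\|x(mT)\|\leq R$ and $v_m\geq v$, those two lemmas show that the solution exists up to $s=(m+1)T$ and that
\[
v_{m+1}\geq v_m+\epsilon T\,(c_0v_m^2-C_1M\epsilon T)\geq v_m+c_0\epsilon Tv^2/2.
\]
Now $v_0\geq v$, and $V_\bl\leq M$ in the ball $\|x\|\leq R$. By induction, the solution must reach the boundary of the ball, and it first does so at some
\[
s\leq T+\frac{2M}{c_0\epsilon v^2}=T+\frac{2M}{c_0}\,\delta^{-9n}.
\]
By Lemma~\ref{le:time} the same arc is described by a solution of $H$, in a time at most $s\max_{\|x\|\leq R}G$. For small $\delta$ this does not exceed $\delta^{-10n}$.

\subsection{Proof of Theorem~\ref{th:two}}
\label{ss:two}

\subsubsection{Instability}

Assume that $\lambda(\omega)=0$. For each small $\delta>0$ there is $\bk\neq\bz$ with $|\bk\cdot\omega|\leq\delta^{10|\bk|}<\min_j|\omega_j|$. Since $\omega_1\omega_2<0$, this forces $k_1k_2>0$, so $\bk$ is a nonzero multiple of an admissible $\bl$. Then $|\bl\cdot\omega|\leq|\bk\cdot\omega|\leq\delta^{10|\bl|}$, and Proposition~\ref{pr:escape} applies with $\Omega=\omega$ and $h=0$. As $R$ is arbitrary and $\delta$ may be taken arbitrarily small, the origin is strongly unstable.

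\subsubsection{Stability}

We use Moser's small twist theorem \cite{moser} in the following form. {\em Let $\alpha\in\R$ and let $\tau$ be an analytic function on a compact interval $J$ with nowhere vanishing derivative. There are an integer $\ell$ and $\sigma>0$ such that the following holds for all $0<\gamma\leq1$. If a smooth embedding of $\T\times J$ in $\T\times\R$ has the form
\[
(\theta,s)\mapsto\big(\theta+\alpha+\gamma\tau(s)+\gamma f(\theta,s),\;s+\gamma g(\theta,s)\big),\qquad\|f\|_{C^\ell}+\|g\|_{C^\ell}<\sigma,
\]
and each simple closed curve that goes round the annulus meets its image, then some simple closed curve that goes round the annulus is mapped onto itself.}

Assume that $\lambda(\omega)>0$, so that $|\bk\cdot\omega|\geq\lambda^{|\bk|}$ for some $\lambda\in(0,1]$ and all $\bk\neq\bz$. We apply Lemma~\ref{le:two} with $H_0=\omega\cdot I$. The operator $\calS$ multiplies each monomial of degree $m$ in $z,\bar z$ by a number of modulus at most $\lambda^{-m}$, and hence preserves convergence. Thus $\chi_1$, $\chi_2$ and $N$ are analytic near the origin. By composing the flows of $\chi_1$ and $\chi_2$ at times $\epsilon$ and $\epsilon^2$, we obtain canonical maps $\Psi_\epsilon={\rm Id}+\calO(\epsilon)$, defined for small $|\epsilon|$ in a fixed closed ball $\mathcal{D}$ about the origin, such that
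\begin{equation}\label{eq:Ktilde}
\widetilde K_\epsilon:=K_\epsilon\circ\Psi_\epsilon=\omega\cdot I+\epsilon+\epsilon^2N(I)+\calO(\epsilon^3).
\end{equation}
Here and below the remainders are analytic in all variables, including $\epsilon$, so the estimates also hold for their derivatives in the phase variables.

We now compute the twist. Since $\sum_{m\geq1}|u_j|^{2m}=I_j^2$, the letters on the $j$-th coordinate axis contribute $-2I_j/\omega_j$ to (\ref{eq:N}). Adding the four letters $(\pm1,\pm1)$ we find
\[
N=-\frac{2I_1}{\omega_1}-\frac{2I_2}{\omega_2}-\frac{4I_1I_2(\omega_1I_2-\omega_2I_1)}{\omega_1^2-\omega_2^2}+\calO(\|I\|^5).
\]
With $\mu=-\omega_1/\omega_2>0$, this gives
\[
\varphi(s):=N(s,\mu s)=c_1s+c_3s^3+\calO(s^5),\qquad c_3=\frac{4\mu(\omega_1^2+\omega_2^2)}{\omega_2(\omega_1^2-\omega_2^2)}\neq0.
\]
Let $s_0>0$ be so small that $\varphi''\neq0$ in $(0,8s_0]$ and that the set $\{I_1\leq8s_0,\ I_2\leq9\mu s_0\}$ lies in the interior of $\mathcal{D}$. In what follows $\epsilon\neq0$ is small, depending on $s_0$.

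At all points of $\mathcal{D}$ where $\widetilde K_\epsilon=0$ we have $I_2=\mu I_1+\calO(\epsilon)$. By the implicit function theorem, the part of this level with $s_0\leq I_1\leq8s_0$ is a graph $I_2=-\Lambda(I_1,\theta_1,\theta_2;\epsilon)$, where
\[
\Lambda=-\mu I_1+\frac{\epsilon+\epsilon^2\varphi(I_1)}{\omega_2}+\calO(\epsilon^3).
\]
On this graph $d\theta_2/dt=\omega_2+\calO(\epsilon^2)\neq0$, and the solutions satisfy
\[
\frac{d\theta_1}{d\theta_2}=\frac{\partial\Lambda}{\partial I_1},\qquad\frac{dI_1}{d\theta_2}=-\frac{\partial\Lambda}{\partial\theta_1}.
\]
The map $\mathcal{M}$ that advances $\theta_2$ from $0$ to $2\pi$ is defined in the annulus $\T\times[2s_0,7s_0]$ and has the form
\[
(\theta_1,I_1)\mapsto\Big(\theta_1-2\pi\mu+\frac{2\pi\epsilon^2}{\omega_2}\varphi'(I_1)+\calO(\epsilon^3),\;I_1+\calO(\epsilon^3)\Big).
\]
Being the flow of a time-dependent Hamiltonian, it is exact symplectic and so has the intersection property. Moser's theorem, with $\gamma=\epsilon^2$, provides an invariant curve $\Gamma\subset\T\times[4s_0,5s_0]$.

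The part of the annulus below $\Gamma$ is connected. Its image under $\mathcal{M}$ misses $\Gamma$ and contains points below $\Gamma$, and therefore lies below $\Gamma$. The same argument applies to the part above $\Gamma$. It follows that no solution in the level $\widetilde K_\epsilon=0$ passes, within $\mathcal{D}$, from $I_1=3s_0$ to $I_1=6s_0$. Indeed $I_1$ changes by $\calO(\epsilon^3)$ in each turn of $\theta_2$, so such a passage would give an orbit of $\mathcal{M}$ or $\mathcal{M}^{-1}$ in the annulus with points on both sides of $\Gamma$. Hence a solution in this level that starts with $I_1<3s_0$ satisfies $I_1<6s_0$ and $I_2<7\mu s_0$ as long as it stays in $\mathcal{D}$, and consequently for all times.

Finally, let $x_0$ be sufficiently close to the origin and put $\epsilon=-H(x_0)$. If $\epsilon=0$, Lemma~\ref{le:time} shows that the actions are constant along the solution of $H$ through $x_0$. Otherwise the preceding conclusion applies to the solution of $\widetilde K_\epsilon$ through $\Psi_\epsilon^{-1}(x_0)$. By Lemma~\ref{le:time}, the solution of $H$ through $x_0$ then stays in $\{I_1\leq7s_0,\ I_2\leq8\mu s_0\}$. As $s_0$ is arbitrarily small, the origin is stable.

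\subsection{Proof of Theorem~\ref{th:div}}
\label{ss:div}

The oscillators with $j\geq3$ are uncoupled and only add $\sum_{j\geq3}\omega_jI_j$ to the normal form. We may thus assume that $d=2$ and $H=H_0/G$, with $H_0=\omega\cdot I+I_1^2/2$. Let $B(I)$ be the normal form of $H$.

\subsubsection{The normal forms of $H$ and $K_\epsilon$}

We work with formal series in $q,p,\epsilon$, and give weight 1 to $q_j$ and $p_j$ and weight 2 to $\epsilon$. A series is {\em normal} if it depends only on $I$ and $\epsilon$. The operators $\exp(L_\chi)$, where $\chi$ has only terms of weight $\geq3$, form a group of ring automorphisms that fix $\epsilon$.

Since $\omega$ is nonresonant, the operator $\psi\mapsto\{\omega\cdot I,\psi\}$ is invertible on the terms of each weight that have zero mean over the angles. Birkhoff's procedure thus yields an element of the group that maps $K_\epsilon=\omega\cdot I+\epsilon+\cdots$ into a normal series $\calN(I,\epsilon)$. This series is unique. Indeed, if $\chi$ is normal, then $\exp(L_\chi)\calN=\calN$. If $\chi$ is not normal and $\psi$ is its zero-mean component of lowest weight, then $\exp(L_\chi)\calN$ has at that weight the zero-mean component $\{\omega\cdot I,\psi\}\neq0$, and is not normal.

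We compute $\calN$ in two ways. If we start as in Lemma~\ref{le:two}, the remaining generators may be taken divisible by $\epsilon^3$, and so
\begin{equation}\label{eq:calN}
\calN=H_0+\epsilon+\epsilon^2N+\calO(\epsilon^3).
\end{equation}

Alternatively, we may first apply the automorphism that normalizes $H$. It maps $K_\epsilon=(H+\epsilon)G$ into $(B+\epsilon)U$, for a series $U$ with constant term 1. If $\psi$ is homogeneous of weight $m\geq1$ and $\chi=(B+\epsilon)\psi$, then
\[
L_\chi\big((B+\epsilon)U\big)=(B+\epsilon)\,\Delta U,\qquad\Delta U:=U\{B,\psi\}+\{U,\chi\}.
\]
The linear operator $\Delta$ raises weights by at least $m$. Hence $\exp(L_\chi)$ preserves the factor $B+\epsilon$ and replaces $U$ by $\exp(\Delta)U$, which equals $U+\{\omega\cdot I,\psi\}$ up to terms of weight $>m$. Taking $m=1,2,\dots$ in turn, we can make $U$ normal. By uniqueness $\calN$ is the product of $B+\epsilon$ and a normal series, so that $\calN(I,-B(I))=0$.

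Together with (\ref{eq:calN}), this gives $H_0=B-B^2N$ modulo $B^3$, and therefore
\[
B=H_0+H_0^2N\qquad\mbox{modulo }H_0^3.
\]
The functions $s=I_1$ and $e=H_0(I)$ are analytic coordinates near $I=0$, and the curve $e=0$ is
\[
I(s)=\Big(s,\,-\frac{\omega_1s+s^2/2}{\omega_2}\Big).
\]
In these coordinates the coefficient of $e^2$ in $B$ is the formal series $Z(s)=N(I(s))$. If $B$ converges, so does $Z$. It remains to prove that $Z$ diverges.

\subsubsection{The poles}

By (\ref{eq:N}), $Z=\sum_{\bk\neq\bz}Z_\bk$, where each $Z_\bk$ is a rational function that is $\calO(s^{2|\bk|-1})$ at $s=0$. Here $\Omega=(\omega_1+I_1,\omega_2)$. If $k_1=0$, then $Z_\bk=-(\partial_{I_2}g_\bk)(I(s))/(2\omega_2)$. If $k_1\neq0$, then
\[
Z_\bk(s)=\frac{g_\bk(I(s))}{2(s-s_\bk)^2}-\frac{(\bk\cdot\partial_Ig_\bk)(I(s))}{2k_1(s-s_\bk)},\qquad s_\bk=-\frac{\bk\cdot\omega}{k_1}.
\]
The numbers $s_\bk$ are real, nonzero and dense in $\R$.

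Choose $0<\rho<|\omega_1|$ so that $|I_j(s)|\leq1/4$ for complex $s$ with $|s|\leq\rho$. By (\ref{eq:gk}), $g_\bk$ is holomorphic and bounded by $3^{-|\bk|}$ in the polydisc $|I_j|\leq1/2$. Cauchy's inequality then gives
\begin{equation}\label{eq:Zbound}
|Z_\bk(s)|\leq C|\bk|\,3^{-|\bk|}
\end{equation}
for $|s|\leq\rho$, provided that $k_1=0$ or $|s-s_\bk|\geq\rho/4$. The constant $C$ does not depend on $\bk$.

Let $\calR$ be the set of letters with $k_1\neq0$ and $|s_\bk|<\rho/2$. For $\bk\in\calR$, the tangent vector to the curve at $s_\bk$ is $I'(s_\bk)=\bk/k_1$. The residues at $s_\bk$ of the two terms of $Z_\bk$ therefore cancel, and
\[
Z_\bk(s)=\frac{A_\bk}{(s-s_\bk)^2}+Y_\bk(s),\qquad A_\bk=\frac12\,g_\bk(I(s_\bk)),
\]
with $Y_\bk$ holomorphic in $|s|\leq\rho$. Both components of $I(s_\bk)$ are real and nonzero, so (\ref{eq:gk}) shows that $0<A_\bk\leq3^{-|\bk|}$, whatever their signs. For the letters $\bk\neq\bz$ outside $\calR$ put $Y_\bk=Z_\bk$. In all cases
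\[
|Y_\bk(s)|\leq C'|\bk|\,3^{-|\bk|}\qquad\mbox{for }|s|\leq\rho/4.
\]
Outside $\calR$ this is (\ref{eq:Zbound}). For $\bk\in\calR$ it follows from (\ref{eq:Zbound}) on the circle $|s|=\rho$ and the maximum principle.

The coefficient of $s^m$ in $A_\bk/(s-s_\bk)^2$ is $(m+1)A_\bk s_\bk^{-m-2}$, which is positive when $m$ is even. By Cauchy's inequality, the moduli of the coefficients of $s^m$ in all the $Y_\bk$ add up to at most $C''(4/\rho)^m$. Hence, for each fixed $\bk\in\calR$ and all even $m$, the coefficient of $s^m$ in $Z$ is at least
\[
A_\bk|s_\bk|^{-m-2}-C''(4/\rho)^m.
\]
If $|s_\bk|<\rho/4$, this shows that the radius of convergence of $Z$ is at most $|s_\bk|$. Since $|s_\bk|$ may be taken arbitrarily small, $Z$ diverges.

\end{document}
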